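\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\UAg}{\mathfrak{A}_g}
\newcommand{\X}{\mathcal{X}}
\newcommand{\un}{\mathbf{u}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Arithmetic points of higher degree are infinite but not dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

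\begin{abstract}
Klingler and Lerer conjectured that a stratum of abelian differentials has only finitely many arithmetic points of degree at least three. We disprove this in every genus $g\ge3$. We then prove, unconditionally, that these points lie over finitely many proper special subvarieties of $\Ag$, and that finiteness does hold for the points with generic endomorphism algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
Our subject is a conjecture that Klingler and Lerer proposed as the core of a Zilber--Pink conjecture for strata of abelian differentials.

\begin{conj}[{\cite[Conjecture 2.14]{KL}}]\label{conj:KL}
Each stratum contains only finitely many arithmetic points of degree at least $3$.
\end{conj}

A stratum parametrizes pairs $(C,[\omega])$, where $C$ is a curve of genus $g$ and $\omega$ is a nonzero holomorphic $1$-form, taken up to scaling, whose zeros have prescribed orders. Write $Z(\omega)$ for the set of zeros.

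\begin{defn}
The point $(C,[\omega])$ is \emph{arithmetic} if it is defined over $\qbar$ and the periods $\int_\gamma\omega$, for $\gamma\in H_1(C,Z(\omega);\Z)$, have algebraic ratios. Its \emph{degree} is the dimension of the smallest quotient $A_\omega$ of $\Jac C$ from which $\omega$ is pulled back.
\end{defn}

Square-tiled surfaces are arithmetic of degree one, and they are dense in every stratum. In higher degree the conditions outnumber the parameters, which is why one expects finiteness. Nevertheless the conjecture fails, and raising the threshold does not repair it.

\begin{thm}\label{thm:false}
Conjecture \ref{conj:KL} is false in every genus $g\ge3$. For $g=3,4$ it fails already among curves with simple Jacobian. Moreover, for every $d$ some stratum contains infinitely many arithmetic points of degree at least $d$.
\end{thm}

The counterexamples come from classical families whose Jacobians have extra endomorphisms. Our main result says that every failure is accounted for by finitely many families with extra Hodge classes.

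\begin{thm}\label{thm:main}
For each $g\ge3$ there is a finite union of proper special subvarieties of $\Ag$ containing the Jacobian of every arithmetic point of genus $g$ and degree at least $3$. In particular, these points are not Zariski dense in any component of any stratum.
\end{thm}

From this we recover the original finiteness statement in the generic case. At an arithmetic point $A_\omega$ has complex multiplication (CM). A CM field of degree $2d$ is called \emph{Weyl} if its Galois closure has the largest possible degree $2^dd!$. Say that an arithmetic point is of \emph{generic type} if $A_\omega$ is simple with CM by a Weyl field $K$, and $\End^0(\Jac C)$ is $K$ or $K\times\Q$.

\begin{thm}\label{thm:generic}
Each stratum contains only finitely many arithmetic points of generic type and degree at least $3$.
\end{thm}

We also answer \cite[Question 2.12]{KL} in the negative: a $\qbar$-bi-algebraic subvariety of a stratum may have no arithmetic point (Proposition \ref{prop:none}). We do not determine the Zariski closure of the arithmetic points inside the special subvarieties of Theorem \ref{thm:main}, and we do not address the Andr\'e--Oort conjecture for strata \cite[Conjecture 2.13]{KL}.

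\subsection{History of the problem and related works}
That algebraic period ratios force complex multiplication is a consequence of W\"ustholz's analytic subgroup theorem; see Shiga--Wolfart \cite{SW}. Klingler and Lerer extended this to relative periods. They compared Conjecture \ref{conj:KL} with the finiteness theorem of Eskin--Filip--Wright for orbit closures \cite{EFW}, and proved non-density in certain orbit closures \cite[Theorem 2.6]{KL}. There the CM factor comes from a factor of the generic Jacobian, so the Andr\'e--Oort theorem applies. Of their other conjectures, Ax--Lindemann was proved by Bakker--Tsimerman \cite{BT}, and linearity was disproved by Deroin--Matheus \cite{DM}. The ball quotients used in Theorem \ref{thm:false} go back to Picard and Shimura \cite{Shi}, and M\"oller studied such families as linear subvarieties of strata \cite{Mol}.

A CM factor that appears only in special fibres poses a problem of Zilber--Pink type \cite{Pink}. Desrousseaux--Tretkoff--Tretkoff \cite{DTT} and Lam--Tripathy \cite{LT} reduced transcendence questions to problems of this kind, with conclusions conditional on Pink's conjecture. Our first step is the same reduction. For curves in $\mathcal A_2$, finiteness of the points with a CM factor was proved by Daw--Orr \cite{DO} under a boundary hypothesis, and without that hypothesis in the preprint \cite{OAI}. We need a statement for subvarieties of dimension up to $3g-1$ of the universal abelian variety. We prove it by the Pila--Zannier method \cite{PZ}, using a logarithmic height bound in the manner of Habegger--Pila \cite{HP}.

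\subsection{Outline of proof of Theorem \ref{thm:main}}
Having a given CM factor of dimension three imposes $3g-3$ conditions in $\Ag$, which is exactly the dimension of $\mathcal M_g$. By Ax--Schanuel, such a factor $B\subset A$ is therefore generically rigid in a Hodge generic family of Jacobians. A curvature computation turns this rigidity into bigness of a tautological line bundle on a Grassmannian. The height attached to that bundle is at most $h_F(B)$ plus the logarithm of the degree of $B$. So $A$ has small height, and the Masser--W\"ustholz estimates give large Galois orbits.

At an arithmetic point, differences of zeros of $\omega$ are also torsion in the CM factor. This extra condition makes the intersection unlikely, and point counting then shows that the Galois orbits are small.

\subsection{Outline of the rest of the paper}
Section \ref{sec:conj} recalls what we need about strata, and Section \ref{sec:examples} gives the counterexamples. Section \ref{sec:shimura} formulates the unlikely intersection theorem and treats its geometric side. Section \ref{sec:heights} contains the height bound. Section \ref{sec:unlikely} carries out the counting and deduces Theorems \ref{thm:main} and \ref{thm:generic}.

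\subsection{Notations and conventions}
We fix $\qbar\subset\CC$. We write $\Ag$ for a connected component of the moduli space of principally polarized abelian varieties with level $4$ structure, and $\pi\colon\UAg\to\Ag$ for the universal family. The level does not affect any statement. An irreducible subvariety of $\Ag$, possibly a point, is \emph{Hodge generic} if it lies in no proper special subvariety. The stable Faltings height is $h_F$, and $\End^0=\End\otimes\Q$ refers to geometric endomorphisms. Definable means definable in $\R_{\mathrm{an},\exp}$. Implied constants never depend on the varying point.

\section{The Finiteness Conjecture}\label{sec:conj}

We use two facts about strata. The first is Veech's theorem that the class of $\omega$ in $\mathbb PH^1(C,Z(\omega);\CC)$ gives local coordinates; see \cite[\S1.1]{KL}. In particular, a stratum with $n$ zeros has dimension $2g+n-2$. The second is the following description of arithmetic points.

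\begin{thm}[{\cite[Theorem 2.2]{KL}}]\label{thm:KL}
A point $(C,[\omega])$ defined over $\qbar$ is arithmetic if and only if the following hold:
\begin{enumerate}
\item $A_\omega$ is isotypic and has CM;
\item $\omega$ is an eigenform for the centre of $\End^0(A_\omega)$;
\item the difference of any two zeros of $\omega$ is torsion in $A_\omega$.
\end{enumerate}
\end{thm}

\section{Cyclic covers}\label{sec:examples}

Theorem \ref{thm:false} is the combination of Propositions \ref{prop:picard} and \ref{prop:beta}.

\subsection{Counterexamples in every genus}

\begin{prop}\label{prop:picard}
For $g=3,4$, the stratum with simple zeros contains infinitely many arithmetic points with simple Jacobian. For each $g\ge5$, some stratum of genus $g$ contains infinitely many arithmetic points of degree $3$.
\end{prop}

\begin{proof}
Let $g\in\{3,4\}$, and let $C$ be the curve $y^3=f(x)$ with $f$ squarefree of degree $g+1$. It has genus $g$, and a basis of holomorphic forms is
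\[
\omega=dx/y,\qquad x^i\,dx/y^2\quad(0\le i\le g-2).
\]
Thus $\omega$ spans an eigenspace of the automorphism $y\mapsto\zeta_3y$. Its zeros are simple and are ramification points of $x$, so their differences are $3$-torsion. If $\Jac C$ is simple with CM, then $C$ is defined over $\qbar$, and the field $\End^0(\Jac C)$ commutes with $\zeta_3$ and so preserves $\CC\omega$. By Theorem \ref{thm:KL}, the point $(C,[\omega])$ is then arithmetic of degree $g$.

This happens for $f=x^4-x$ and $f=x^5-1$. Indeed, the automorphisms $(\zeta_9^3x,\zeta_9y)$ and $(\zeta_5x,\zeta_3y)$ act on the basis above by primitive $9$th and $15$th roots of unity, giving CM by $\Q(\zeta_9)$ and $\Q(\zeta_{15})$. A Galois automorphism preserving the CM type must fix $\zeta_3$, because the multiplicities $1$ and $g-1$ differ. It then fixes the embedding attached to $\omega$, so it is trivial. Hence both Jacobians are simple.

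The Jacobians of the curves $y^3=f(x)$ contain a dense open subset of a special subvariety of dimension $g-1$ \cite{Shi}, \cite[Table 1]{Moo}. Hecke orbits are dense in this subvariety. So infinitely many of these Jacobians are isogenous to the one just found, which proves the first assertion.

Now take one of the points of genus $3$. Pull $\omega$ back to a connected cover of degree $m\ge2$ which either is unramified, or has exactly two simple ramification points, lying over two zeros of $\omega$. Such covers exist: send one handle generator to an $m$-cycle and the others to the identity, and in the second case send the two local loops to the same transposition. The genus is $2m+1$ or $2m+2$. The relative periods of the pullback are relative periods of $\omega$, so it is arithmetic of degree $3$. By the de Franchis--Severi theorem we obtain infinitely many distinct curves.
\end{proof}

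\subsection{Counterexamples of unbounded degree}
Let $p$ be an odd prime and $a=(p-1)/p$. For $s\in\qbar\setminus\{0,\pm1\}$, let $C_s$ be the compact Riemann surface of
\[
y=(x^2-1)^{-a}(x^2-s^2)^{a-3/2},\qquad\text{and put}\qquad\omega_s=(x-s)\,y\,dx.
\]

\begin{prop}\label{prop:beta}
The points $(C_s,[\omega_s])$ are arithmetic of degree at least $(p-1)/2$. They lie in one stratum, and infinitely many of them are distinct.
\end{prop}

\begin{proof}
The curve $C_s$ is a cyclic cover of $\mathbb P^1$ of degree $2p$, branched at $\pm1$ and $\pm s$. Since $1/2<a<1$, the form $\omega_s$ is holomorphic. Its zeros lie over the branch points, with orders independent of $s$. The cross-ratio of the branch points varies with $s$, and $C_s$ has finitely many automorphisms, so infinitely many curves occur.

Put $\eta=t^{-a}(1-t)^{a-3/2}dt$ and
\[
t_1=\frac{x^2-1}{s^2-1},\qquad t_2=\frac{x^{-2}-1}{s^{-2}-1}.
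\]
Substitution shows that $t_1,t_2$ lift to maps from $C_s$ to the Riemann surface of $\eta$, and that $xy\,dx$ and $y\,dx$ are algebraic multiples of $t_1^*\eta$ and $t_2^*\eta$. Both $t_i$ send the branch points into $\{0,1\}$. The homology of the Riemann surface of $\eta$, relative to the points over $\{0,1\}$, is generated by the lifts of $[0,1]$. Hence all relative periods of $\omega_s$ lie in $\qbar\cdot\int_0^1\eta$.

Finally, the smallest rational subspace of $H^1(C_s)$ whose complexification contains $\omega_s$ is stable under the deck group, and a generator has an eigenvalue of order $2p$ on it. So it has dimension at least $p-1$, and it lies in $H^1(A_{\omega_s})$.
\end{proof}

\subsection{A brief digression: subvarieties without arithmetic points}
A subvariety of a stratum is \emph{$\qbar$-bi-algebraic} if it is defined over $\qbar$ and is also algebraic over $\qbar$ in period coordinates.

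\begin{prop}\label{prop:none}
Some $\qbar$-bi-algebraic subvariety contains no arithmetic point.
\end{prop}

\begin{proof}
Fix a point $(C,[\omega])$ of genus $3$ from Proposition \ref{prop:picard}, and a zero $z$ of $\omega$. By Raynaud's theorem \cite{Ray}, the number $M$ of points $q\in C$ with $q-z$ torsion is finite. Pull $\omega$ back to the double covers of $C$ branched at $2M$ points $q_i\notin Z(\omega)$. Let $S$ be a component of the closure of this locus in its stratum.

The variety $S$ is defined over $\qbar$ and has dimension $2M$. In period coordinates it lies in the pullback of the space of classes in $H^1(C,Z(\omega)\cup\{q_i\})$ whose image in $H^1(C,Z(\omega))$ is proportional to $\omega$. This space is defined over $\qbar$ and has dimension $2M+1$, so $S$ is $\qbar$-bi-algebraic. Every point of $S$ is a pullback by a double cover with $2M$ distinct branch points, and the ramification points are zeros. So condition (3) of Theorem \ref{thm:KL} never holds.
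\end{proof}

\section{Reduction to Shimura theory}\label{sec:shimura}

\subsection{CM quotients in the universal abelian variety}
For $1\le d\le g$, let $\Sigma_d\subset\UAg(\qbar)$ be the set of pairs $(A,x)$ such that $A$ has a CM quotient of dimension at least $d$ in which $x$ becomes torsion. Put
\[
c(d)=\dim\Ag-\dim\mathcal A_{g-d}=dg-\tfrac12d(d-1).
\]
This is strictly increasing in $d$, and $c(3)=3g-3$. We will deduce Theorem \ref{thm:main} from the following case of Pink's conjecture.

\begin{thm}\label{thm:ZP}
Let $X\subset\UAg$ be an irreducible closed subvariety over $\qbar$ such that $Y=\pi(X)$ is Hodge generic. Assume one of the following:
\begin{enumerate}
\item[(i)] $X$ lies in the zero section and $\dim Y<c(d)$;
\item[(ii)] $\dim Y=c(d)$, $\dim X<c(d)+d$, and $X$ contains a non-torsion point.
\end{enumerate}
Then $X\cap\Sigma_d$ is not Zariski dense in $X$.
\end{thm}

\subsection{Uniformization}
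Let $H=\Z^{2g}$ with its standard symplectic form $\psi$, and let $\check D$ be the Grassmannian of Lagrangians $F\subset H_\CC$. Siegel space embeds in $\check D$ by sending $\tau$ to the kernel $F_\tau$ of $(p,q)\mapsto p+\tau q$. Let $\check\X$ be the variety of pairs $(F,v)$ with $v\in H_\CC/F$, and let $\X$ be its part over Siegel space. We write $\un$ for the uniformization $\X\to\UAg$, and also for that of $\Ag$. A point of $\X$ is uniquely of the form $(F_\tau,u\bmod F_\tau)$ with $u\in H_\R$. We call $u$ its \emph{Betti coordinate}.

Let $I$ be the variety of pairs $(W,\ell)$, where $W\subset H_\CC$ is isotropic of dimension $d$ and $\ell\in W^\vee$. For a closed subset $\Gamma\subset I$ put
\[
L(\Gamma)=\{(F,v)\in\check\X:\ W\subset F\text{ and }\psi(\cdot,v)|_W=\ell\text{ for some }(W,\ell)\in\Gamma\}.
\]
This is Zariski closed, since the possible $W\subset F$ form a projective variety and determine $\ell$. If $\Gamma$ is a point, then $L(\Gamma)$ has codimension $c(d)+d$, and its image in $\check D$ has codimension $c(d)$. The group $P=H_\CC\rtimes\mathrm{Sp}(H_\CC)$ acts compatibly on $\check\X$ and $I$.

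We use the Ax--Schanuel theorem of Gao \cite{Ga20}, which extends that of Mok--Pila--Tsimerman \cite{MPT}.

\begin{thm}[Ax--Schanuel]\label{thm:AS}
Let $X\subset\UAg$ and $L\subset\check\X$ be closed algebraic subsets. Let $R$ be an irreducible analytic component of $L\cap\un^{-1}(X)$, and let $T$ be the smallest weakly special subvariety containing $\un(R)$. Then
\[
\dim R+\dim T\le\dim R^{\mathrm{Zar}}+\dim\un(R)^{\mathrm{Zar}}.
\]
The same holds for $\Ag$ and $\check D$.
\end{thm}

Since $\mathrm{Sp}_{2g}$ is almost simple, the only positive-dimensional weakly special subvariety of $\Ag$ through a Hodge generic point $A$ is $\Ag$ itself. Such an $A$ is simple. Hence a positive-dimensional weakly special subvariety of $\UAg$ through $(A,x)$ is $\UAg$, the fibre $A$, or a torsion multisection. The first of these remarks gives the following.

\begin{cor}\label{cor:AS}
Let $Y\subset\Ag$ and $L\subset\check D$ be closed algebraic subsets with $\dim Y\le\codim L$. Then every point of $L\cap\un^{-1}(Y)$ lying over a Hodge generic point is isolated in this intersection.
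\end{cor}

\subsection{Isolated intersections}

\begin{lem}\label{lem:isolated}
Let $X$ be as in Theorem \ref{thm:ZP}. Let $(\Gamma_t)_{t\in\mathcal T}$ be an algebraic family of closed subsets of $I$ of dimension at most one, with $\mathcal T$ of finite type. There is a dense Zariski open $U\subset X_\CC$ such that $L(\Gamma_t)\cap\un^{-1}(U)$ is discrete for every $t$.
\end{lem}

\begin{proof}
Enlarge the family so that it is stable under $P$. Call a smooth point of $X$ \emph{bad} if one of its lifts is a non-isolated point of $L(\Gamma_t)\cap\un^{-1}(X)$ for some $t$. We show that a very general point is not bad, and that the bad points form a constructible set. These two facts give the lemma.

In case (i), the image of $L(\Gamma_t)$ in $\check D$ has codimension at least $c(d)-1\ge\dim Y$. By Corollary \ref{cor:AS}, a very general point is not bad.

In case (ii), a very general $(A,x)\in X$ has $A$ Hodge generic, $x$ non-torsion and $\dim(X\cap A)\le d-1$. Suppose that a component $R$ of positive dimension passes through a lift of it. Then $T$ is $\UAg$ or $A$. If $T=\UAg$, Theorem \ref{thm:AS} gives
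\[
1+\dim\UAg\le\bigl(\dim\UAg-c(d)-d+1\bigr)+\bigl(c(d)+d-1\bigr).
\]
If $T=A$, we use that $L(\Gamma_t)$ meets each fibre of $\check\X\to\check D$ in dimension at most $g-d+1$, and get $1+g\le(g-d+1)+(d-1)$. Both inequalities are false.

For constructibility we work on the bundle of frames, as in \cite{BT,BU}. The de Rham realizations of the $1$-motives $[\Z\xrightarrow{x}A]$ form an algebraic vector bundle on $X^{\mathrm{sm}}$, with an algebraic Hodge filtration and Gauss--Manin connection. Consider its isomorphisms with $H_\CC\oplus\CC$ that respect the weight filtration, the symplectic form and the trivial quotient. They form a $P$-torsor $\Omega$ with an algebraic horizontal foliation, and the Hodge filtration defines a morphism $\mathrm{ev}\colon\Omega\to\check\X$. On each leaf, $\mathrm{ev}$ is a $P$-translate of a local lift of $X$ to $\X$.

Thus the bad set is the image of the set of $(r,t)\in\Omega\times\mathcal T$ such that the leaf through $r$ meets $\mathrm{ev}^{-1}L(\Gamma_t)$ in positive dimension at $r$. If $(\mathcal O,\mathfrak m)$ is the local ring of this intersection, the condition says that $\mathcal O/\mathfrak m^j$ has length at least $j$ for all $j$. Taylor coefficients along the leaves are regular functions, so for each $j$ this is a Zariski closed rank condition. The set of such $(r,t)$ is therefore closed, and its image is constructible.
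\end{proof}

\section{Heights and Galois orbits}\label{sec:heights}

\subsection{A height bound}
Let $\mathbb G\to\Ag$ be the Grassmann bundle of $d$-dimensional subspaces of $\Lie A$. For an abelian subvariety $B\subset A$, let $\chi(B)$ be the Euler characteristic of the restricted polarization, so that $\chi(B)^2=\#(B\cap B^\perp)$.

\begin{prop}\label{prop:height}
Let $Z\subset\mathbb G$ be an irreducible closed subvariety over $\qbar$ whose image $Y\subset\Ag$ is Hodge generic, with $\dim Y\le c(d)$. There is a dense open $Z^\circ\subset Z$ such that
\[
h_F(A)\ll\max\{1,h_F(B),\log\chi(B)\}
\]
for all abelian subvarieties $B\subset A$ with $(A,\Lie B)\in Z^\circ(\qbar)$.
\end{prop}

We may assume $\dim Z>0$. Let $\mathcal S$ be the tautological subbundle on $\mathbb G$, with the metric induced by the Riemann form, and let $Q=\det\mathcal S^\vee$.

\begin{lem}\label{lem:curvature}
The curvature of $Q$ is semipositive, and its restriction to $Z^{\mathrm{sm}}$ is positive definite at some point.
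\end{lem}

\begin{proof}
Work locally over Siegel space and put $y=\operatorname{Im}\tau$. The Riemann form on $\Lie A=\CC^g$ has matrix $y^{-1}$. If the $g\times d$ matrix $s$ is a holomorphic frame of $\mathcal S$, then the curvature of $Q$ has potential $\varphi=\log\det(s^*y^{-1}s)$.

Restrict to a holomorphic disc with coordinate $t$. Write $\tau'=\partial_t\tau$ and $\nabla s=y\,\partial_t(y^{-1}s)$. After a holomorphic change of frame we may assume that $s^*y^{-1}s=1$ and $s^*y^{-1}\nabla s=0$ at the centre of the disc. Since $\partial_ty=\tau'/2i$, we have
\[
\partial_t(s^*y^{-1}s)=s^*y^{-1}\nabla s,\qquad
\partial_{\bar t}\nabla s=\tfrac14\,\tau'y^{-1}\overline{\tau'}y^{-1}s.
\]
With $\|m\|^2=\operatorname{tr}(m^*y^{-1}m)$, it follows that at the centre
\begin{equation}\label{eq:curv}
\partial_t\partial_{\bar t}\varphi=\|\nabla s\|^2+\tfrac14\|\overline{\tau'}y^{-1}s\|^2\ge0.
\end{equation}
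Put $a=y^{-1}\bar s$, and let $W\subset F_\tau$ be the span of the columns of $\binom{-\tau a}{a}$. The subspace $W$ is independent of the frame and depends real-analytically on the point of $\mathbb G$. The pair $(\tau,W)$ determines that point. If \eqref{eq:curv} vanishes, then $\partial_{\bar t}a=0$ and $\tau'a=0$, and hence $\partial_ta=-y^{-1}\tau'a/2i=0$. So every null vector of the curvature lies in the kernel of $dW$.

Suppose that the curvature is degenerate everywhere on $Z^{\mathrm{sm}}$. Choose an open set on which $dW$ has constant rank, and in it a point over a Hodge generic point of $Y$. Through this point passes a non-constant real arc on which $W$ is constant, so $\tau$ is not constant on it. But $\{F:F\supset W\}$ has codimension $c(d)\ge\dim Y$ in $\check D$. This contradicts Corollary \ref{cor:AS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:height}]
It suffices to prove the inequality on a dense open subset of a generically finite cover of $Z$. By Gabber's lemma \cite{Del}, or by \cite{FC}, some such cover has a projective flat model $\mathcal Z$ over a ring of integers on which the abelian scheme extends to a semiabelian scheme $\mathcal G$. After blowing up, we may assume that $\mathcal S$ extends to a subbundle of $\Lie\mathcal G$. We may also assume that the generic fibre $\overline Z$ is smooth and geometrically irreducible, with normal crossings boundary $\partial$. Let $h\ge1$ be an ample Weil height on $\overline Z$.

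At each archimedean place let $\lambda\ge2$ be a local height for $\partial$. Near the boundary, in a suitable frame of $\Lie\mathcal G$, the Riemann form is $y^{-1}$ with
\begin{equation}\label{eq:growth}
1\ll y\ll\lambda
\end{equation}
as positive matrices. This is the usual logarithmic growth of the period matrix in a semiabelian degeneration; see \cite{FC}. Applied to $\det(\Lie\mathcal G)^\vee$, it gives $h_F(A)\ll h$.

By \eqref{eq:growth}, the plurisubharmonic potentials $\varphi$ are bounded above near $\partial$. They therefore extend, and define a closed positive current in $c_1(Q)$ on $\overline Z$. By Lemma \ref{lem:curvature}, the top power of its absolutely continuous part has positive integral. Boucksom's criterion \cite[Theorem 1.2]{Bou} then says that $Q$ is big. Hence a Weil height $h_Q$ for $Q$ satisfies
\begin{equation}\label{eq:big}
h\ll\max(1,h_Q)
\end{equation}
on a dense open subset of $\overline Z\setminus\partial$.

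Let $z$ be a point of this subset lying over $(A,\Lie B)$, and extend it to an integral point of $\mathcal Z$. Write $\widehat\deg\,z^*Q$ for the normalized Arakelov degree with respect to the Riemann form. By \eqref{eq:growth} we have $\varphi\ge-O(\log\lambda)$. The average of $\lambda$ over the conjugates of $z$ is $O(h(z))$. Concavity of the logarithm gives
\begin{equation}\label{eq:logsing}
h_Q(z)\le\widehat\deg\,z^*Q+O(\log2h(z)).
\end{equation}

Enlarge the field so that $B$ is defined and has semistable N\'eron model $\mathcal B$. The group $z^*\mathcal G$ is the identity component of the N\'eron model of $A$, and $z^*\mathcal S$ is saturated in its Lie algebra. So $\Lie\mathcal B$ maps into $z^*\mathcal S$ with finite cokernel. Thus
\begin{equation}\label{eq:bost}
\widehat\deg\,z^*Q\le-\widehat\deg\Lie\mathcal B=h_F(B)+\tfrac12\log\chi(B)+O(1).
\end{equation}
The equality is Bost's formula \cite{Bos}; it holds because the period lattice of $B$ has covolume $\chi(B)$ for the Riemann form. Combine \eqref{eq:big}, \eqref{eq:logsing} and \eqref{eq:bost}, and absorb the term $\log2h(z)$.
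\end{proof}

\subsection{Arithmetic estimates}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field of degree $D$, and put $h=\max(1,h_F(A))$. We use four known results, whose constants depend only on $g$ and $\epsilon$.
\begin{enumerate}
\item[(A)] The discriminant of $\End(A)$ for the Rosati form is $\ll(Dh)^{\kappa_0}$, for some $\kappa_0=\kappa_0(g)$ \cite{MW,GR23}.
\item[(B)] A simple CM abelian variety of dimension at most $g$, with endomorphism ring a maximal order $\mathcal O_K$, has Faltings height at most $O_\epsilon(|\operatorname{disc}K|^\epsilon)$ \cite[\S3]{Tsi}. This rests on the averaged Colmez formula.
\item[(C)] On a CM abelian variety of dimension at most $g$ over a number field of degree $D$, a rational torsion point has order $\ll D^2$ \cite{Sil,GR18}.
\item[(D)] At each complex embedding, the nonzero periods of $A$ have squared norm $\gg(Dh)^{-1}$ \cite[Th\'eor\`eme 1.1]{GR14}.
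\end{enumerate}

\subsection{Large Galois orbits}
Choose finitely many integral translates of Siegel's fundamental domain that cover $\Ag$. Let $\mathfrak F\subset\X$ be the set of points over these with Betti coordinate in $[0,1]^{2g}$. The restriction $\un|_{\mathfrak F}$ is surjective and definable \cite{PS}.

For $(\beta,b)\in\End(H_\CC)\times H_\CC$, let $\Gamma(\beta,b)\subset I$ be the finite set of pairs $(W,\psi(\cdot,b)|_W)$ in which $W$ is a sum of full eigenspaces of $\beta$. For $X$ as in Theorem \ref{thm:ZP}, consider the definable set
\[
E=\{(\beta,b,\tilde x)\in\End(H_\R)\times H_\R\times\mathfrak F:\ \un(\tilde x)\in X,\ \tilde x\in L(\Gamma(\beta,b))\}.
\]
Let $X(T)$ be the set of points $\un(\tilde x)$ with $(\beta,b,\tilde x)\in E$ for some rational $(\beta,b)$ of multiplicative height at most $T$. Let $k$ be a number field over which $\UAg$ and $X$ are defined.

\begin{prop}\label{prop:galois}
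Let $\Sigma\subset X\cap\Sigma_d$ be Zariski dense in $X$. Assume that for every $(A,x)\in\Sigma$ the largest CM abelian subvariety $B\subset A$ has dimension exactly $d$. Then there are a Zariski dense subset $\Sigma'\subset\Sigma$ and constants $C,\kappa>0$ with the following property. If $\xi\in\Sigma'$ and $D=[k(\xi):\Q]$, then all conjugates of $\xi$ over $k$ lie in $X(CD^\kappa)$.
\end{prop}

\begin{proof}
The Zariski closure of the triples $(A,x,\Lie B)$ has a component dominating $X$. Apply Proposition \ref{prop:height} to the image $Z\subset\mathbb G$ of this component. We find a Zariski dense $\Sigma'\subset\Sigma$ on which the height bound holds. Let $\xi=(A,x)\in\Sigma'$. Call a quantity \emph{small} if it is at most a constant times a fixed power of $Dh$.

\emph{Step 1: a generator of the centre.} By (A) and Minkowski's theorem, $\End(A)$ has a basis of small Rosati norms. By Cramer's rule its structure constants are small. So the centre of $\End^0(A)$ has a basis of integral elements of small norm. The elements that fail to generate the centre as an algebra lie in boundedly many proper subspaces. Hence the centre is $\Q[\beta]$ for some $\beta\in\End(A)$ of small norm.

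Let $N$ be the absolute value of the discriminant of the minimal polynomial of $\beta$. It is small, and $N$ times the maximal order of the centre lies in $\Z[\beta]$. As $B$ is a sum of isotypic components, the orthogonal projector $e$ onto $B$ is a central idempotent. Thus $Ne\in\End(A)$. It follows that $B\cap B^\perp\subset B[N]$, so $\chi(B)\le N^d$.

\emph{Step 2: the height.} Let $\mathcal O=\prod\mathcal O_{K_i}$ be the maximal order of $e\Q[\beta]$; then $|\operatorname{disc}K_i|\le N$. The lattice $\mathcal O\cdot H_1(B,\Z)$ lies in $N^{-1}H_1(B,\Z)$, and it is a direct sum of rank one modules over the rings $\mathcal O_{K_i}$. So $B$ has an isogeny of degree at most $N^{2d}$ to a product of varieties as in (B). By Faltings's isogeny inequality, $h_F(B)\le O_\epsilon(N^\epsilon)$. The height bound, with $\epsilon$ small enough, now gives $h\ll(Dh)^{1/2}$. Hence $h\ll D$, and small quantities are bounded by a power of $D$.

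\emph{Step 3: the rational point.} The point $Ne(x)\in B$ is torsion, because $\xi\in\Sigma_d$ and $\dim B=d$. The endomorphisms of $A$ are defined over an extension of $k(\xi)$ of bounded degree. So by (C) the order $n$ of $Ne(x)$ is small.

Lift $\xi$ to $\tilde x\in\mathfrak F$, with period matrix $\tau$ and Betti coordinate $u$, and put $b=eu$. Then $nNb\in H$. By reduction theory and (D), the Riemann norm on $H_\R$ and the standard norm agree up to a small factor. For the Riemann norm, $e$ has operator norm one, and the operator norm of $\beta$ is bounded by its Rosati norm. Thus $(\beta,b)$ is rational of small height.

Let $W=eH_\CC\cap F_\tau$. Since $B$ has CM, each eigenspace of the centre in $eH_\CC$ has pure Hodge type. Hence $W$ is a sum of eigenspaces of $\beta$. For $w\in W$ we have $\psi(w,u)=\psi(w,eu)$. This shows that $(\beta,b,\tilde x)\in E$.

The numbers $h,D,N,n$ and the Rosati norm of $\beta$ are Galois invariant. So Step 3 applies to each conjugate of $\xi$, with the same bounds.
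\end{proof}

\section{Unlikely intersection}\label{sec:unlikely}

\subsection{Counting}
We need the Pila--Wilkie argument with control on degrees. Its main step \cite[Proposition 6.2]{PW} concerns a definable family of subsets of $\R^n$ of dimension less than $n$. It says that for each $\epsilon>0$, the rational points of height at most $T$ in any member lie on $O(T^\epsilon)$ hypersurfaces, of degree bounded independently of $T$ and of the member.

\begin{lem}\label{lem:cells}
Let $(E_t)$ be a definable family of subsets of $\R^n\times\R^{n'}$, let $\pr$ be the first projection, and let $\epsilon>0$. There is $\delta$ such that, uniformly in $t$, the points of $E_t$ with rational projection of height at most $T$ are covered by $O(T^\epsilon)$ connected definable analytic submanifolds $M\subset E_t$ of the following kind: $\pr(M)$ lies in an algebraic subset of $\CC^n$ defined over $\R$, of degree at most $\delta$ and of dimension $\dim\pr(M)$.
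\end{lem}

\begin{proof}
We induct on $m=\max_t\dim\pr(E_t)$, the empty family being trivial. If $m<n$, apply the result just quoted to the images of $\pr(E_t)$ in all coordinate spaces $\R^{m+1}$, and intersect the cylinders over the resulting hypersurfaces. This covers the rational points by $O(T^{\epsilon/2})$ algebraic sets $V$ of dimension at most $m$, taken from a fixed algebraic family. If $m=n$, take $V=\CC^n$.

The sets $E_t\cap\pr^{-1}(V)$ form a definable family. By analytic cell decomposition \cite{vdDM}, each is a union of boundedly many analytic cells. The cells with projection of dimension $m$ are as required. The others lie in finitely many definable families with smaller $m$, to which we apply the induction hypothesis with $\epsilon/2$.
\end{proof}

\begin{prop}\label{prop:count}
Let $X$ be as in Theorem \ref{thm:ZP} and let $\epsilon>0$. There is a dense Zariski open $U\subset X_\CC$ with $\#(X(T)\cap U)\ll T^\epsilon$.
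\end{prop}

\begin{proof}
Apply Lemma \ref{lem:cells} to $E$, with $\pr(\beta,b,\tilde x)=(\beta,b)$, and obtain $\delta$. Let $\gamma\subset\End(H_\CC)\times H_\CC$ be a point or an algebraic curve of degree at most $\delta$. The Zariski closure $\Gamma_\gamma$ of $\bigcup_{(\beta,b)\in\gamma}\Gamma(\beta,b)$ has dimension at most one. These closures lie in one algebraic family, since the unions form a constructible family. Let $U$ be given by Lemma \ref{lem:isolated} for this family.

It suffices to show that $\tilde x$ is constant on each manifold $M$ of Lemma \ref{lem:cells} that has a point over $U$. Suppose not. Let $V\supset\pr(M)$ be the algebraic set given by that lemma, and let $m=\dim V$. Since $M$ is connected and analytic, a general point of $M$ lies over $U$ and has $d\tilde x\ne0$. At such a point we may also assume that $\pr$ is a submersion onto the smooth $m$-dimensional locus of $V(\R)$.

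If $m=0$, let $\gamma$ be the point $\pr(M)$. Otherwise choose a tangent vector $w$ with $d\tilde x(w)\ne0$ and $d\pr(w)\ne0$. Cut $V$ by a transverse real affine subspace of codimension $m-1$ to get a curve $\gamma$ of degree at most $\delta$ tangent to $d\pr(w)$. In both cases $M\cap\pr^{-1}(\gamma)$ contains an arc over $U$ on which $\tilde x$ is not constant. Its image lies in $L(\Gamma_\gamma)\cap\un^{-1}(U)$, which is discrete. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ZP}]
We use descending induction on $d$. Suppose that $X\cap\Sigma_d$ is dense. If $d<g$, case (i) for $d+1$, applied to the zero section over $Y$, shows that the points with a CM subvariety of dimension greater than $d$ are not dense. Discard them. Proposition \ref{prop:galois} then gives $\Sigma'$, $C$ and $\kappa$.

Apply Proposition \ref{prop:count} with $\epsilon=1/(2\kappa)$. The $\qbar$-points of $X\setminus U$ lie in a proper closed subset of $X$ defined over $k$, and we remove this subset from $\Sigma'$. A remaining point has $D/[k:\Q]$ conjugates, all in $X(CD^\kappa)\cap U$. Hence $D\ll D^{1/2}$, so $D$ is bounded. Thus $\Sigma'\subset X(T)\cap U$ for a single $T$, and $\Sigma'$ is finite. Then $X$ is a point of $\Sigma_d$, which is impossible because $Y$ is Hodge generic.
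\end{proof}

\subsection{Return to strata}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y$ be a component of the Zariski closure of the Jacobians in question, and suppose that $Y$ is Hodge generic. By Theorem \ref{thm:KL}, each of these Jacobians has a CM quotient of dimension at least $3$. We have $\dim Y\le3g-3=c(3)$, and Theorem \ref{thm:ZP}(i) excludes strict inequality. So $\dim Y=3g-3$.

The stratum with a single zero has dimension $2g-1<3g-3$. We may therefore restrict to points where $\omega$ has two distinct zeros $z_1,z_2$. By Theorem \ref{thm:KL}, the pairs $(\Jac C,z_1-z_2)$ lie in $\Sigma_3$. Let $X$ be a component of their Zariski closure that dominates $Y$. Then
\[
\dim X\le\dim\mathcal M_{g,2}=3g-1<c(3)+3.
\]
By Theorem \ref{thm:ZP}(ii), $X$ consists of torsion points, so it is killed by a single integer $n$. A curve with $n(z_1-z_2)\sim0$ is a degree $n$ cover of $\mathbb P^1$, totally ramified over $0$ and $\infty$, with at most $2g$ other branch points. Such curves depend on at most $2g-1$ parameters. This contradicts $\dim Y=3g-3$, so every component $Y$ lies in a proper special subvariety.

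The last assertion follows because each component of a stratum has Zariski dense monodromy in $\mathrm{Sp}_{2g}$ \cite{Gut}, and so has Hodge generic image in $\Ag$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Suppose not. Then there is a smooth irreducible locally closed subvariety $S$ of a stratum, with $\dim S>0$, in which the arithmetic points of generic type and of some fixed degree $d\ge3$ are Zariski dense. We freely replace $S$ by finite \'etale covers, and label the zeros $z_1,\dots,z_n$.

We first show that $A_\omega$ comes from a factor of the generic Jacobian. This is clear if $d=g$, so let $d<g$. At one of our points write $H_1(C,\Q)=H'\oplus H''$, where $H'$ corresponds to $A_\omega$. The Hodge group of $H'$ is a torus acting irreducibly. That of $H''$ is semisimple and acts absolutely irreducibly, as the endomorphism algebra is $\Q$. So the Hodge group of $\Jac C$ is their product. It contains $(-1,1)$, and it acts irreducibly on the last summand of
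\[
\mathfrak{sp}(H'\oplus H'')=\mathfrak{sp}(H')\oplus\mathfrak{sp}(H'')\oplus(H'\otimes H'').
\]
The Lie algebra $\mathfrak m$ of the generic Hodge group of $S$ is stable under this product. Hence $\mathfrak m$ either contains $H'\otimes H''$ or lies in the first two summands. But $H'\otimes H''$ generates the whole Lie algebra, and $\mathfrak m$ is a proper subalgebra by Theorem \ref{thm:main}. So $\mathfrak m$ preserves $H'$ and $H''$, and the Jacobian splits up to isogeny over $S$.

At each of our points, $A_\omega$ is isogenous to one of the two factors. Passing to a dense subset, we obtain a principally polarized abelian scheme $\mathcal B\to S$ of relative dimension $d$, a quotient of the Jacobian, whose fibres at our points are isogenous to $A_\omega$. By density, $\omega$ is pulled back from $\mathcal B$ throughout $S$.

Map $S$ to the $(n-1)$-st fibre power of $\mathfrak A_d$ by $\mathcal B$ and the sections $z_i-z_1$. By Theorem \ref{thm:KL}, our points go to torsion points on CM fibres, which are special points. By the Andr\'e--Oort theorem for this mixed Shimura variety \cite{Ga17,Tsi}, the closure $X$ of the image is special. Its projection $X_0\subset\mathcal A_d$ is special and contains a Weyl CM point. By Chai--Oort \cite[Lemma 3.5]{CO}, $X_0$ is a point, a Hilbert modular variety, or all of $\mathcal A_d$. The generic endomorphism field $K_0$ of $\mathcal B$ then has degree $2d$, $d$ or $1$ respectively. The form $\omega$ is a $K_0$-eigenform at our points, hence everywhere.

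After a finite cover of $X_0$, the variety $X$ is a torsion translate of an abelian subscheme of $\mathcal B^{n-1}$. This subscheme is isogenous to $\mathcal B^r$ for some $r$. Thus $\dim X=\dim X_0+rd$, and the sections $z_i-z_1$ satisfy $n-1-r$ independent $K_0$-linear relations modulo torsion.

Now consider period coordinates on $S$. The absolute class of $\omega$ lies in a fixed eigenspace of dimension $2d/[K_0:\Q]$. Each relation among the sections expresses a linear combination of the integrals $\int_{z_1}^{z_i}\omega$ in terms of absolute periods, with locally constant coefficients. So the period vectors lie locally in a linear space of dimension $2d/[K_0:\Q]+r$. We conclude that
\[
\dim X_0+rd\le\dim S\le\frac{2d}{[K_0:\Q]}+r-1.
\]
If $X_0$ is a point, this forces $r=0$ and $\dim S=0$. If $X_0$ is a Hilbert modular variety, it gives $d\le1$. If $X_0=\mathcal A_d$, it gives $d(d+1)/2\le2d-1$, that is, $d\le2$. Each case is a contradiction.
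\end{proof}

\end{document}
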